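# A short proof of $H^s$ well-posedness, $s>2$, for the Einstein vacuum equations in CMCSH gauge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Qian Wang's theorem that the Einstein vacuum equations in the constant mean curvature, spatially harmonic (CMCSH) gauge are locally well posed in $H^s\times H^{s-1}$ for every $s>2$. The key $L^2_tL^\infty_x$ estimate comes from a Kirchhoff inequality on light cones and an elementary bound for the overlap of two spheres. The cones are controlled by one Schauder estimate and one linear ODE.

## 1. Introduction

### 1.1 The theorem

Let $\Sigma$ be a closed, connected, orientable 3-manifold with a fixed smooth metric $\hat g$, and put $\mathcal H^r=H^r(\Sigma)\times H^{r-1}(\Sigma)$. On $I\times\Sigma$ consider
$$\mathbf g=-n^2dt^2+g_{ij}(dx^i+Y^idt)(dx^j+Y^jdt),$$
with connection $\mathbf D$, unit normal $\mathbf T=n^{-1}(\partial_t-Y)$ and second fundamental form $k_{ij}=-\frac12\mathcal L_{\mathbf T}\mathbf g_{ij}$. Bold symbols refer to $\mathbf g$, hats to $\hat g$, and other geometric symbols to $g$. Put $U=\Gamma-\hat\Gamma$, $V=g^{ij}U_{ij}$ and $\bar\partial=\partial_t-\mathcal L_Y$. The *reduced system* of Andersson and Moncrief [AM] is
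$$\bar\partial g=-2nk,\qquad \bar\partial k=-\nabla^2n+n\big(\mathrm{Ric}+(\operatorname{tr}k)k-2k\cdot k-\tfrac12\mathcal L_Vg\big),\tag{1.1}$$
$$Bn:=-\Delta n+|k|^2n=1,\qquad P_gY=-2nk^{ij}U_{ij}+2k(\nabla n)-(\operatorname{tr}k)\nabla n.\tag{1.2}$$
Here
$$P_gY:=\Delta Y+\mathrm{Ric}(Y)-\mathcal L_YV-2\nabla^iY^jU_{ij}=g^{ij}\big(\hat\nabla_i\hat\nabla_jY+\hat R(Y,\partial_i)\partial_j\big).$$
The last equality is the $g$-trace of $\mathcal L_YU=\mathcal L_Y\nabla-\mathcal L_Y\hat\nabla$. The vacuum equations in CMCSH gauge are (1.1)–(1.2) together with
$$\operatorname{tr}k=t,\qquad V=0,\qquad R_g-|k|^2+(\operatorname{tr}k)^2=0,\qquad \operatorname{div}k=\nabla\operatorname{tr}k.\tag{1.3}$$
For rough solutions we require $(n,Y)\in L^\infty_tH^2$ and read the equations in distributions. We write $|\mathbf D\phi|=|\mathbf T\phi|+|\nabla\phi|$.

**Theorem 1** (Wang [W1]). *Let $s>2$, $t_0<0$ and $M_0>0$. There are positive constants $T_*$, $M_1$ and $M_2(r)$ with the following property. Let $(g^0,k^0)$ satisfy (1.3) at $t=t_0$, and let*
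$$\|(g^0,k^0)\|_{\mathcal H^s}\le M_0,\qquad g^0\ge M_0^{-1}\hat g,\qquad \|P_{g^0}^{-1}\|_{L^2\to H^2}\le M_0.\tag{1.4}$$
*Put $I_*=[t_0-T_*,t_0+T_*]$.*

*(i) There is a unique solution $(g,k)\in C(I_*,\mathcal H^s)\cap C^1(I_*,\mathcal H^{s-1})$ of (1.1)–(1.3) with these data.*

*(ii) $\|(\hat\nabla g,k)\|_{L^2L^\infty}+\|(\hat\nabla g,k)\|_{L^\infty H^{s-1}}\le M_1$.*

*(iii) For $2<r\le s$ and $\tau\in I_*$, the problem $\Box_{\mathbf g}\psi=0$, $(\psi,\partial_t\psi)(\tau)=(\psi_0,\psi_1)\in\mathcal H^r$, has a unique solution with $(\psi,\partial_t\psi)\in C(I_*,\mathcal H^r)$, and*
$$\|(\psi,\partial_t\psi)\|_{L^\infty\mathcal H^r}+\|\mathbf D\psi\|_{L^2L^\infty}\le M_2(r)\|(\psi_0,\psi_1)\|_{\mathcal H^r}.$$

*(iv) Without the third condition in (1.4), the estimates in (ii) and (iii) still hold for every smooth solution with $|Y|_g\le n$ on a subinterval of $I_*$ containing $t_0$.*

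**On the hypotheses.** The last two conditions in (1.4) are implicit in [W1]. That paper proves a priori estimates when $\partial_t$ is timelike, which is our (iv). It takes its solutions from [AM], where $P_g$ must be invertible.

Some such condition is necessary for (i). Let $\hat g$ be the round metric on $SU(2)$. A non-round left-invariant (Bianchi IX) solution is in CMCSH gauge. Its pull-back by suitable time-dependent right translations is a second solution with the same data.

If $\hat g$ has negative sectional curvature, the third condition is automatic after enlarging $M_0$. Indeed, when $V=0$, integration by parts gives $-\int\hat g(P_gY,Y)\,d\mu_g\gtrsim\|Y\|_{H^1}^2$.

We display the dependence of $M_2$ on $r$ because the case $r=2$ fails already in Minkowski space [KM].

### 1.2 Previous results

Andersson and Moncrief [AM] treated $s>5/2$. For quasilinear wave equations this classical threshold was lowered by Bahouri–Chemin [BC], Tataru [T] and Klainerman–Rodnianski [KR1]. The range $s>2$ has been reached by two methods.

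* **Vector fields.** Klainerman and Rodnianski [KR2] treated the vacuum equations in wave coordinates, in three papers. Wang simplified their method and proved Theorem 1 in [W1], using the causal geometry of [W2]. She treated general quasilinear equations in [W3]. The Strichartz estimate is reduced to frequency-dependent time intervals, then to a decay estimate, then to a conformal energy bound. That bound needs flux estimates, Hodge systems, and control of derivatives of the null expansion.
* **Wave packets.** Smith and Tataru [ST] treated general quasilinear equations. They prove energy estimates on characteristic surfaces, build a wave packet parametrix, and estimate its error.

The bounded $L^2$ curvature theorem [KRS] reaches $s=2$, in a different gauge, by a much longer argument. We know of no proof for $s>2$ simpler than those above.

### 1.3 What is new

We replace these constructions by the following linear theorem and its direct proof. Norms of spacetime tensors are those of their normal and tangential components.

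**Theorem 2.** *Let $0<\alpha<1$ and $K\ge1$. There is $T_0\in(0,1]$ with the following property. Let $\mathbf g$ be smooth on $I\times\Sigma$, where $I$ is compact of length $T\le T_0$. Let $m\ge1$ be continuous on $I$, with $\|m\|_{L^2(I)}\le K$. Suppose that at each time*

1. *$g\ge K^{-1}\hat g$, $\;n\ge K^{-1}$ and $\|(g,n,Y)\|_{C^\alpha}\le K$;*
2. *$\|(\hat\nabla g,k,\hat\nabla n,\hat\nabla Y)\|_{C^\alpha}\le m$;*
3. *$\mathbf{Ric}=\operatorname{Sym}\mathbf DZ+Q$ for a smooth 1-form $Z$, with $\|Z\|_{C^\alpha}\le m$ and $\|Q\|_{C^\alpha}\le m^2$.*

*Then for $0<\sigma<\frac12$, every smooth $\phi$ with $|\Box_{\mathbf g}\phi|\le m|\mathbf D\phi|$ satisfies*
$$\|\phi\|_{L^2L^\infty}\le C(K,\alpha,\sigma)\,T^\sigma\|(\phi,\mathbf T\phi)\|_{L^\infty\mathcal H^{1+\sigma}}.$$

No Sobolev norm of the metric appears, and neither does $\partial_tn$ or $\partial_tY$.

The simplification comes from positivity. In three space dimensions the $L^2L^\infty$ estimate is a bound for spherical means of $|\mathbf D\phi|$, and it needs no cancellation. So Kirchhoff's formula with the *flat* amplitude suffices, because its errors are again spherical means. We therefore need only a pointwise bound on the second fundamental form of a cone, and no bound on its derivatives.

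Section 2 proves Theorem 2. Sections 3–5 deduce Theorem 1, including the construction of rough solutions, for which [W1] refers to [KR2, ST]. Uniqueness is proved without assuming an $L^2L^\infty$ bound on the competing solution.

**Borrowed ideas.** Absorbing $Z$ into the null expansion is due to [KR1]. Combining Raychaudhuri's equation with elliptic estimates is common to [KR2, ST, W1]. Smith and Tataru also deduce cone geometry from regular wavefronts, count overlaps, and estimate differences one derivative lower. Kirchhoff formulas on curved cones go back to Sobolev; see [KR3]. Lemma 6 is a curved version of the two-sphere argument of Kolasa and Wolff [KW]. The first-order system (4.1) comes from [AM, W1].

**Quoted results.** We use textbook facts: elliptic regularity, Sobolev, product and Moser inequalities, interpolation, the Hardy–Littlewood maximal theorem, and the Riccati and Gauss–Codazzi equations. Beyond these we quote only the following.

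**Classical existence** [AM, §§2–3]. *If $(g,k)$ is smooth, $g$ is Riemannian, and $B,P_g:H^2\to L^2$ are invertible, then (1.1)–(1.2) has a smooth solution with these data for a short time. The data need not satisfy (1.3).*

## 2. Proof of Theorem 2

Constants in this section depend on $K$ and $\alpha$, and in §2.6 also on $\sigma$. We decrease $T_0$ finitely many times.

### 2.1 Local coordinates

Let $I=[0,T]$ and $x_0\in\Sigma$. Work in a chart around $x_0$ from a fixed finite atlas. Solve $\dot c=-Y(t,c)$, $c(0)=x_0$, and take as new coordinates
$$\int_0^tn(t',c(t'))\,dt',\qquad g(0,x_0)^{1/2}(x-c(t)).$$
We call them $(t,x)$ again. The slices, $\mathbf T$ and $k$ are unchanged. The bounds in the hypotheses, and $T$, change by bounded factors.

Replace $m$ by $m+T^{-1/2}$, and let $m^*$ be its uncentred maximal function on $I$. Then
$$T^{-1/2}\le m\le m^*,\qquad \int_I(m^*)^2\lesssim1,\qquad \int_Im^*\lesssim T^{1/2}.\tag{2.1}$$
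On the axis $x=0$ we have $n=1$ and $Y=0$. Also $g(0,0)=\mathrm{Id}$ and $|\partial_tg|\lesssim m$. Let $\eta$ be a small absolute constant. We can choose first $R$, and then $T_0\ll R$, so that
$$|n-1|+|Y|+|g-\mathrm{Id}|\le\eta\qquad\text{for }|x|\le R.\tag{2.2}$$
A bounded number of the tubes $\{|x|\le R/8\}$ cover $I\times\Sigma$. It suffices to estimate $\phi$ on one of them.

### 2.2 Rays and fronts

A *ray* is a null geodesic parametrized by $t$. Rays solve Hamilton's equations for $\mathsf H=n|\xi|_g-Y\cdot\xi$:
$$\dot X=nN-Y,\qquad\dot\xi=-\partial_x\mathsf H,\qquad N=g^{-1}\xi/|\xi|_g.$$
Thus $|\dot X|\le2$ and $|\dot\xi|\lesssim m|\xi|$. The relative change of $\xi$ along a ray is therefore $O(T^{1/2})$. Since $\mathsf H$ is homogeneous of degree one in $\xi$, for any family of rays with parameter $y$,
$$\xi\cdot\partial_yX\ \text{ is independent of }t.\tag{2.3}$$
Put $L=\mathbf T+N$, so that $d/dt=nL$ along a ray. Then
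$$\mathbf D_L\mathbf T=\nabla\log n-k(N),\qquad \mathbf D_LL=\kappa L,\qquad\kappa=N\log n-k(N,N).\tag{2.4}$$

A *front* is a two-parameter family of rays with $\xi\cdot\partial_yX=0$. Where $X(t,\cdot)$ is an immersion, the front sweeps out a null hypersurface whose sections $S_t$ have unit normal $N$. Let $\theta=\nabla N$ be the second fundamental form of $S_t$ in the slice, and let $\chi=\theta-k|_{TS_t}$ be the null second fundamental form. The vectors $J=\partial_yX$ and the area element satisfy
$$\dot J=n\chi J+O(m)|J|,\qquad \tfrac{d}{dt}\,dS=n\operatorname{tr}\chi\,dS.\tag{2.5}$$
The first formula follows by differentiating $\dot X=nN-Y$ in $y$. In a parallel orthonormal frame of $L^\perp/L\cong TS_t$, the Riccati equation is
$$L\chi=\kappa\chi-\chi^2-\mathcal R,\qquad\operatorname{tr}\mathcal R=\mathbf{Ric}(L,L).\tag{2.6}$$
The curvature matrix $\mathcal R$ depends only on the ray, not on the front.

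**Lemma 3.** *Every ray that meets $\{|x|\le R/4\}$ belongs to a front that is immersed for all $t\in I$ and satisfies $|\chi|\lesssim m$.*

*Proof.* Choose $t_1$ with $m(t_1)\lesssim T^{-1/2}$. Let $S$ be the Euclidean sphere of radius $R/4$ through $X(t_1)$ whose outward conormal there has the direction of $\xi(t_1)$. From each $y\in S$ issue, at time $t_1$, the ray with the outward unit conormal. By (2.3) this is a front, and it stays in $|x|<R$.

Put $h=\operatorname{tr}\chi+Z(L)$. Hypothesis 3 and (2.4) give $\mathbf{Ric}(L,L)=L(Z(L))-\kappa Z(L)+Q(L,L)$. So the trace of (2.6) becomes
$$\dot h=n\big(\kappa h-|\chi|^2-Q(L,L)\big).\tag{2.7}$$
On a graph $x^3=f(x^1,x^2)$, with conormal $\beta=(-\partial f,1)$ and tangent vectors $e_A=\partial_A+(\partial_Af)\partial_3$, we have
$$\theta_{AB}=-|\beta|_g^{-1}\big(\partial_A\partial_Bf+\beta\cdot\Gamma(e_A,e_B)\big).\tag{2.8}$$
In particular $\|h(t_1)\|_{C^\alpha(S)}\le C_0T^{-1/2}$. Suppose that on an interval containing $t_1$,
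$$|\partial_yX-\mathrm{Id}|\le\tfrac1{10},\qquad\|h\|_{C^\alpha(S)}\le3C_0T^{-1/2}.\tag{2.9}$$

Then $X(t,\cdot)$ is a bi-Lipschitz embedding. The equation for $\xi$ gives
$$|\dot\xi(y)-\dot\xi(\tilde y)|\lesssim m\big(|y-\tilde y|^\alpha+|\xi(y)-\xi(\tilde y)|\big),$$
so $\|\xi(t)\|_{C^\alpha(S)}\lesssim1$ by Gronwall's inequality. Hence around each of its points, after a rotation, $S_t$ is a graph over a disc of fixed radius with $\|f\|_{C^{1,\alpha}}\lesssim1$.

Take the trace of (2.8) with the induced metric $\gamma$. Since $\operatorname{tr}\theta=h-Z(L)+\operatorname{tr}_\gamma k$ and $T^{-1/2}\le m$, we get
$$\|\gamma^{AB}\partial_A\partial_Bf\|_{C^\alpha}\lesssim m.$$
The coefficients $\gamma^{AB}$ are uniformly elliptic and bounded in $C^\alpha$. The linear interior Schauder estimate gives $\|f\|_{C^{2,\alpha}}\lesssim m$ on a smaller disc. Therefore $\|\chi\|_{C^\alpha}\lesssim m$.

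Now (2.5) and (2.7) give
$$|\partial_yX-\mathrm{Id}|\lesssim\int_Im\lesssim T^{1/2},\qquad\|h\|_{C^\alpha}\le C_0T^{-1/2}+C\int_Im^2.$$
For small $T_0$ these improve (2.9). By continuity, (2.9) holds on all of $I$. ∎

### 2.3 Light cones

Let $p=(t_p,x_p)$ with $|x_p|\le R/4$. The rays $X(t,\omega)$ through $p$ with $\xi(t_p)=\omega\in\mathbb S^2$ form a front, with sections $S_t(p)$. Along each of them put $\ell=\int_{t_p}^tn\,dt$. Thus $L\ell=1$ and $|\ell|\approx|t-t_p|$.

**Lemma 4.** *For $t\ne t_p$, the map $\omega\mapsto(X(t,\omega)-x_p)/(t-t_p)$ is within $C\eta$ of the inclusion $\mathbb S^2\subset\mathbb R^3$ in $C^1$, with $C$ absolute. In particular it is a bi-Lipschitz embedding. Moreover*
$$|\chi-\ell^{-1}\mathrm{Id}|\lesssim m^*(t).\tag{2.10}$$

*Proof.* Fix a ray through $p$. Let $\chi_0$ be the null second fundamental form, along this ray, of the front from Lemma 3. Both $\chi$ and $\chi_0$ solve (2.6), and the curvature cancels on subtraction. Near the vertex $\ell\chi\to\mathrm{Id}$. So $W=(\chi-\chi_0)^{-1}$ is defined there and solves the *linear* equation
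$$LW=\mathrm{Id}+\chi_0W+W\chi_0-\kappa W,\qquad W(t_p)=0.$$
Since $|\chi_0|+|\kappa|\lesssim m$, Gronwall's inequality gives $|W|\lesssim|\ell|$, and then
$$|W-\ell\,\mathrm{Id}|\lesssim|\ell|\,\Big|\int_{t_p}^tm\Big|\ll|\ell|.$$
So $W$ stays invertible, and $|W^{-1}-\ell^{-1}\mathrm{Id}|\lesssim m^*(t)$. This proves (2.10) up to the first conjugate point.

On that interval, (2.5) gives $\frac d{dt}(J/\ell)=O(m^*)|J/\ell|$ for $J=\partial_\omega X$. At the vertex, $J/\ell$ tends to $\partial_\omega N(p,\omega)=\mathrm{Id}+O(\eta)$. Hence $J/\ell=\mathrm{Id}+O(\eta)+O(T^{1/2})$, which excludes conjugate points. Together with $\dot X=\omega+O(\eta)+O(T^{1/2})$, this gives the $C^1$ bound. ∎

### 2.4 The Kirchhoff inequality

For $t<t_p$ put
$$\mathcal A_t(p)=\int_{S_t(p)}\Big(\frac{|\mathbf D\phi|}{t_p-t}+\frac{|\phi|}{(t_p-t)^2}\Big)dS.$$

**Lemma 5.** $\displaystyle|\phi(p)|\lesssim\mathcal A_0(p)+\int_0^{t_p}m^*(t)\,\mathcal A_t(p)\,dt.$

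*Proof.* On the past cone of $p$ put $\underline L=\mathbf T-N$, and let $e_1,e_2$ be an orthonormal frame of $S_t$. Then $\Box_{\mathbf g}\phi=-\mathbf D^2\phi(L,\underline L)+\sum_A\mathbf D^2\phi(e_A,e_A)$.

By (2.4), $\mathbf D_L\underline L=2\mathbf D_L\mathbf T-\kappa L=O(m)$. The part of $\sum_A\mathbf D_{e_A}e_A$ normal to $S_t$ is $-(\operatorname{tr}\theta)N-(\operatorname{tr}_\gamma k)\mathbf T$. Using (2.10) and $2N=L-\underline L$, we obtain
$$\Box_{\mathbf g}\phi=-L\underline L\phi+\Delta_{S_t}\phi+\ell^{-1}(L\phi-\underline L\phi)+O(m^*)|\mathbf D\phi|.$$
So $\Psi=\phi-\ell\,\underline L\phi$ satisfies $L\Psi=-\ell\,\Delta_{S_t}\phi+O(m^*|\ell|)|\mathbf D\phi|$. By (2.5) and (2.10),
$$\frac d{dt}\int_{S_t}\frac{\Psi}{\ell^2}\,dS=\int_{S_t}\frac n{\ell^2}\Big(L\Psi+\Big(\operatorname{tr}\chi-\frac2\ell\Big)\Psi\Big)dS=\int_{S_t}\nabla_{S_t}\frac n\ell\cdot\nabla_{S_t}\phi\,dS+O(m^*\mathcal A_t).$$
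We have $|\partial_\omega\ell|\lesssim\int_t^{t_p}m|J|\lesssim\ell^2m^*(t)$. Hence $|\nabla_{S_t}(n/\ell)|\lesssim m^*/|\ell|$, and the whole right side is $O(m^*\mathcal A_t)$. Finally, $\int_{S_t}\ell^{-2}\Psi\,dS\to4\pi\phi(p)$ as $t\to t_p$. Integrate over $[0,t_p]$. ∎

### 2.5 The overlap of two spheres

Write $x=(x',x^3)$. When $\xi_3>0$, call $\zeta=\xi'/\xi_3$ the *slope* of a ray. Fix $a=1/100$. The ray that has slope $\zeta$ at $(t_1,x)$ has horizontal position
$$x'+(t-t_1)\Theta(\zeta)$$
at time $t$, where $\Theta$ depends on $t_1,x,t$. By Lemma 4, $\Theta$ is $O(\eta)$-close in $C^1$ to $\zeta/\sqrt{1+|\zeta|^2}$. We fix $\eta$ so small that
$$|\Theta(0)|\le a/10,\qquad\|d\Theta-\mathrm{Id}\|\le1/10\quad\text{for }|\zeta|\le10a.\tag{2.11}$$
Then $\Theta$ maps $\{|\zeta|<10a\}$ diffeomorphically onto a set containing the disc of radius $8a$ about $0$. For small $T_0$, slopes in this range change by at most $a/10$ along a ray.

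Fix $\tau\in I$. For $p$ with $t_p>\tau$ and $|x_p|\le R/8$, put $r_p=t_p-\tau$. The *cap* of $p$ is the part of $S_\tau(p)$ reached by rays with slope $|\zeta|<a$ at $p$. Let $\nu_p$ be area measure on the cap.

**Lemma 6.** *If $b=t_p-t_q>0$, then for all $\rho>0$,*
$$(\nu_p\otimes\nu_q)\{|y-\tilde y|\le\rho\}\lesssim r_pr_q\,\rho^2\min(1,\rho/b).$$

*Proof.* By Lemma 4, each of the two measures gives mass $O(\rho^2)$ to a ball of radius $\rho$. So the left side is $O(r_q^2\rho^2)$. Since $r_q,b\le r_p$, this suffices if $\rho\ge b$ or $\rho\ge ar_q$.

Now let $\rho<ar_q$. Let $\mathcal E$ be the set of points in the cap of $p$ that lie within $\rho$ of the cap of $q$. It is enough to prove
$$\nu_p(\mathcal E)\lesssim r_pr_q\,\rho/b.\tag{2.12}$$

*A defining function for the cap of $q$.* Let $y$ lie in the convex set $\{|y|<R/4,\ |y'-x_q'|<8ar_q\}$. Exactly one ray from $(\tau,y)$ with slope $|\zeta_2|<10a$ has horizontal position $x_q'$ at time $t_q$. Let $\varphi(y)$ be its third coordinate at that time. By (2.3),
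$$d\varphi=\lambda\,(\zeta_2,1)\cdot dy,\qquad\lambda=\xi_3(\tau)/\xi_3(t_q)\in[\tfrac12,2].$$
So $\varphi$ is uniformly Lipschitz. It equals $x_q^3$ on the cap of $q$.

*Coordinates on the sphere of $p$.* Let
$$\Omega=\{z\in\mathbb R^2:\ |z-x_p'|<2ab,\ |z-x_q'|<5ar_q\}.$$
For $z\in\Omega$, take the ray through $p$ given by (2.11) whose horizontal position at time $t_q$ is $z$. Let $y(z)$ and $\zeta_1$ be its position and slope at time $\tau$. By (2.11), $|\zeta_1|<2.5a$ and $|z-y'(z)|<3ar_q$. So $\Phi(z)=\varphi(y(z))$ is defined on $\Omega$.

For the ray from $p$ to a point of $\mathcal E$, (2.11) gives $|z-x_p'|\le1.2ab$ and $|z-x_q'|\le1.4ar_q+\rho+1.2ar_q$. Hence
$$\mathcal E\subset y\big(\{z\in\Omega:\ |\Phi(z)-x_q^3|\le C\rho\}\big).\tag{2.13}$$

*Monotonicity.* The covector $(\zeta_1,1)$ is conormal to $S_\tau(p)$. Therefore $d\Phi=\lambda(\zeta_2-\zeta_1)\cdot dy'$. Put $w=z-x_q'$. Applying (2.11) at the vertices $(\tau,y)$ and $p$, respectively, gives
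$$|r_q(\zeta_1-\zeta_2)-w|\le\tfrac19|w|,\qquad\Big|\frac b{r_p}\,dy'(w)-w\Big|\le\tfrac29|w|.$$
It follows that
$$-d\Phi(w)\ge\frac{r_p}{4br_q}|w|^2.$$

Each half-line from $x_q'$ meets the convex set $\Omega$ in an interval, along which $\Phi$ decreases at this rate. On the part of the interval where $|\Phi-x_q^3|\le C\rho$, we thus have $\int|w|\,d|w|\lesssim\rho\,br_q/r_p$. In polar coordinates, the planar set in (2.13) therefore has area $O(\rho\,br_q/r_p)$. The map $z\mapsto y(z)$ multiplies area by $O(r_p^2/b^2)$. This proves (2.12). ∎

### 2.6 Conclusion

Let $G_\beta>0$ be the kernel of $(1-\Delta)^{-\beta/2}$ on $\mathbb R^3$. For $0<\beta<3/2$ we have $G_\beta*G_\beta=G_{2\beta}\lesssim|y|^{2\beta-3}$. Write $f=G_\beta*h$ and apply Cauchy–Schwarz. For every positive measure $\nu$ this gives
$$\int|f|\,d\nu\lesssim\|f\|_{H^\beta}\Big(\iint|y-\tilde y|^{2\beta-3}\,d\nu\,d\nu\Big)^{1/2}.\tag{2.14}$$
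Summing Lemma 6 over dyadic $\rho$ gives
$$\iint|y-\tilde y|^{2\sigma-3}\,d\nu_p\,d\nu_q\lesssim r_pr_q|t_p-t_q|^{2\sigma-1}.$$

Let $p(t)=(t,x(t))$ be any measurable choice of vertices, and let $c\ge0$ satisfy $\|c\|_{L^2(\tau,T)}=1$. Apply (2.14) with $\beta=\sigma$ to $\nu=\int c(t)(t-\tau)^{-1}\nu_{p(t)}\,dt$. By Young's inequality, the double integral is at most a constant times
$$\iint c(t)c(t')|t-t'|^{2\sigma-1}dt\,dt'\lesssim T^{2\sigma}.$$
A fixed finite number of rotated caps cover each sphere. By duality,
$$\Big\|\sup_{|x|\le R/8}\frac1{t-\tau}\int_{S_\tau(t,x)}|f|\,dS\Big\|_{L^2(\tau,T)}\lesssim T^\sigma\|f\|_{H^\sigma}.$$
Next apply (2.14) with $\beta=1+\sigma$ to area measure on $S_\tau(p)$. This gives $r_p^{-2}\int_{S_\tau(p)}|f|\lesssim r_p^{\sigma-1/2}\|f\|_{H^{1+\sigma}}$.

Use these two bounds for $\mathbf D\phi(\tau)$ and $\phi(\tau)$, cut off to the chart. We obtain
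$$\big\|\sup_x\mathcal A_\tau(t,x)\big\|_{L^2(\tau,T)}\lesssim T^\sigma\|(\phi,\mathbf T\phi)(\tau)\|_{\mathcal H^{1+\sigma}}.$$
Lemma 5, Minkowski's inequality and (2.1) now prove Theorem 2. ∎

## 3. The reduced system

From now on fix $\epsilon=\min\{\frac{s-2}2,\frac14\}$ and $\alpha=\epsilon/4$. Constants depend on $s,t_0,M_0$ and the exponents involved. Put
$$E_r=1+\|(g,k)\|_{\mathcal H^r},\qquad m=1+\|(\partial g,k)\|_{C^\alpha}.$$
Here $\partial$ denotes any member of a fixed smooth global frame $\partial_1,\partial_2,\partial_3$, which exists because $\Sigma$ is an orientable 3-manifold. We identify tensors with their components, and set $D=\partial_t-Y^a\partial_a$ and $\Delta_0=g^{ab}\partial_a\partial_b$.

We use the following schematic notation. Finite sums and smooth coefficients are understood.

* $\mathsf p$ is one of $1,\partial g,k$, and $\mathsf w$ is one of $n,Y,\partial n,\partial Y$.
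* $\mathsf q$ is an expression $f(x,g)\,\mathsf p\,\mathsf p$ with $f$ smooth.
* $\pi$ is an expression $f\mathsf p$ or $f\mathsf w$, with $f(x,g,n,Y)$ smooth and polynomial in $(n,Y)$.

DeTurck's identity $\mathrm{Ric}-\frac12\mathcal L_Vg=-\frac12\Delta_0g+\mathsf q$ turns (1.1)–(1.2) into
$$Dg=-2nk+g\mathsf w,\qquad Dk=-\tfrac12n\Delta_0g-\partial^2n+\mathsf{qw},\qquad\Delta_0(n,Y)=(-1,0)+\mathsf{qw}.\tag{3.1}$$
Every term $\mathsf{qw}$ that occurs here has the form $\pi\pi$.

Let $C^0=L^\infty$, and $C^{-\beta}=B^{-\beta}_{\infty,\infty}$ for $\beta>0$. The standard paraproduct estimate states that for $\rho>0$ and $\beta_1,\beta_2\ge0$,
$$\|f_1f_2\|_{H^\rho}\lesssim\|f_1\|_{C^{-\beta_1}}\|f_2\|_{H^{\rho+\beta_1}}+\|f_2\|_{C^{-\beta_2}}\|f_1\|_{H^{\rho+\beta_2}}.\tag{3.2}$$
We use it with the embeddings $\partial^iL^\infty\subset C^{-i}$ and $H^1\subset C^{-1/2}$.

If $g$ is uniformly positive and bounded in $H^{2+\epsilon}$, and $h\in H^2$, then
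$$\|h\|_{H^{\rho+2}}\lesssim\|\Delta_0h\|_{H^\rho}+\|h\|_{L^2}\qquad(0\le\rho\le1).\tag{3.3}$$
This follows by freezing coefficients, since a cut-off of $g-g(x_0)$ to a small ball is small in $L^\infty\cap W^{1,3}$. For smooth $g$ and $h$, the same argument with (3.2) gives (3.3) for all $\rho>0$, with the extra term $\|g\|_{H^{\rho+1}}\|h\|_{C^1}$ on the right.

Let $\mathcal B$ be the closed ball in $\mathcal H^{2+\epsilon}$ about $(g^0,k^0)$ of a small radius $c_1=c_1(s,t_0,M_0)$. By (1.4) and $|k^0|^2\ge t_0^2/3$, on $\mathcal B$ we have $g\gtrsim\hat g$, $\|k\|_{L^2}\gtrsim1$ and $\|P_g^{-1}\|_{L^2\to H^2}\le2M_0$.

**Lemma 7.** *On $\mathcal B$, the operators $B^{-1},P_g^{-1}:H^\rho\to H^{\rho+2}$ are uniformly bounded for $0\le\rho\le\frac12$. The map $(g,k)\mapsto(n,Y)$ defined by (1.2) is Lipschitz from $\mathcal H^2$ to $H^2$, and $\|(n,Y)\|_{H^{5/2+\epsilon}}\lesssim1$. If $(g,k)$ is smooth, then $n\gtrsim1$, $\|\pi\|_{C^\alpha}\lesssim m$, and for $r>2$,*
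$$\|\pi\|_{H^{r-1}}+\|(n,Y)\|_{H^{r+1/2}}\lesssim E_r,\qquad\|\pi\pi\|_{H^{r-1}}+\|(n,Y)\|_{H^{r+1}}\lesssim mE_r.\tag{3.4}$$

*Proof.* The mean $\bar h$ of a function $h$ satisfies $|\bar h|\lesssim\|kh\|_{L^2}+\|k\|_{L^3}\|h-\bar h\|_{L^6}$. Hence $\|h\|_{H^1}^2\lesssim\int hBh\,d\mu_g$. The lower-order operators $B+\Delta_0$ and $P_g-\Delta_0$ map $H^{3/2}\to L^2$ and $H^2\to H^{1/2}$. So (3.3) and interpolation give the bounds on the inverses. In particular $\|(n,Y)\|_{H^2}\lesssim1$. Subtracting two copies of (1.2) gives the Lipschitz bound.

By (3.2) and Moser's inequality, for $\rho>0$,
$$\|\pi\|_{H^\rho}\lesssim E_{\rho+1}+\|(n,Y)\|_{H^{\rho+1}},\qquad\|\pi\pi\|_{H^\rho}\lesssim\|\pi\|_{H^{\rho+1/2}}.\tag{3.5}$$
Apply (3.3) to $\Delta_0(n,Y)=\pi\pi$, first with $\rho=\frac12$ and then with $\rho=\frac12+\epsilon$. This bounds $(n,Y)$ in $H^{5/2+\epsilon}\subset C^{1,\epsilon}$, and so $\|\pi\|_{C^\alpha}\lesssim m$.

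The case $\rho=r-\frac32$ gives $\|(n,Y)\|_{H^{r+1/2}}\lesssim E_r+\|(n,Y)\|_{H^r}$. Interpolation yields the first half of (3.4). Then (3.2) gives $\|\pi\pi\|_{H^{r-1}}\lesssim mE_r$, and the case $\rho=r-1$ gives the second half.

At a minimum of $n$ we have $|k|^2n\ge1$, so $n>0$. Solve $(1-\Delta)h=|k|^2$. Then $\|h\|_{L^\infty}\lesssim\|h\|_{H^2}\lesssim1$, and $\Delta(\log n+h)\le h-1/n$. At a minimum of $\log n+h$ this gives $1/n\le h$. Hence $n\gtrsim1$ everywhere. ∎

Next we compute the Ricci tensor of a smooth solution of the reduced system. Following [AM], put
$$A=\operatorname{tr}k-t,\qquad\mathcal C=R_g-|k|^2+(\operatorname{tr}k)^2-\operatorname{div}V,\qquad\mathcal M=\nabla\operatorname{tr}k-2\operatorname{div}k.$$
Then (1.3) says that $A,V,\mathcal C,\mathcal M$ vanish. Differentiate $\operatorname{tr}k$ and $V$ using (1.1), and then use (1.2):
$$\begin{aligned}\bar\partial A&=n\mathcal C+Bn-1=n\mathcal C,\\ \bar\partial V&=P_gY+2nk^{ij}U_{ij}-2\operatorname{div}(nk)+\nabla(n\operatorname{tr}k)=n\mathcal M.\end{aligned}\tag{3.6}$$
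The Gauss–Codazzi equations and (1.1) give
$$\mathbf{Ric}(\mathbf T,\mathbf T)=\mathcal C,\qquad\mathbf{Ric}(\mathbf T,\cdot)|_{T\Sigma}=\tfrac12(\nabla A+\mathcal M),\qquad\mathbf{Ric}|_{T\Sigma}=\tfrac12\mathcal L_Vg.\tag{3.7}$$
Define $Z$ by $Z(\mathbf T)=A$ and $Z|_{T\Sigma}=g(V,\cdot)$. By (3.6) and (3.7), the corresponding three components of $Q=\mathbf{Ric}-\operatorname{Sym}\mathbf DZ$ are
$$V\log n,\qquad\tfrac12A\nabla\log n,\qquad-Ak.$$

Call a smooth solution of (1.1)–(1.2) on a compact interval $I\ni t_0$ *controlled* if it takes values in $\mathcal B$, $\|m\|_{L^2(I)}\le1$, and $|I|\le T_0$. We have shown that **a controlled solution satisfies the hypotheses of Theorem 2**, with a uniform $K$ and a constant multiple of $m$. Here $T_0$ is the time that Theorem 2 gives for this $K$.

## 4. Linear estimates

Fix a controlled solution and consider
$$Du=nv+F,\qquad Dv=n\Delta_0u+G.\tag{4.1}$$
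Write $u_1=(u,\partial u,v)$, and let $\mathcal U(t,\tau)$ be the homogeneous solution operator. The coefficients are smooth, so estimates for smooth data and sources extend by density. If $F=0$, then $v=\mathbf Tu$ and
$$n\Box_{\mathbf g}u=-Dv+n\Delta u+n(\operatorname{tr}k)v+\nabla n\cdot\nabla u=-G+\pi\cdot(\partial u,v).\tag{4.2}$$

**Energy estimates.** Let $F=G=0$ and $e=u^2+g^{ab}\partial_au\,\partial_bu+v^2$. Then $De=2\partial_b(ng^{ab}v\,\partial_au)+O(m)e$. Integration and Gronwall's inequality bound $\mathcal U$ on $\mathcal H^1$.

The pair $\partial(u,v)$ solves (4.1) with sources $\mathsf wu_1$ and $\pi\,\partial u_1$. Since $\mathsf w$ is bounded in $H^{3/2+\epsilon}$, their $\mathcal H^1$ norm is $O(m\|(u,v)\|_{\mathcal H^2})$. So $\mathcal U$ is also bounded on $\mathcal H^2$. By interpolation,
$$\|\mathcal U(t,\tau)\|_{\mathcal H^\rho\to\mathcal H^\rho}\lesssim1\qquad(1\le\rho\le2).\tag{4.3}$$

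For $r>2$ write $r=l+\rho$ with $l\in\mathbb N$ and $1<\rho\le2$. Apply at most $l$ derivatives to (4.1). The commutators are sums of terms $\partial^i\pi\,\partial^ju_1$, with $i+j\le l-1$ in the first equation and $i+j\le l$ in the second. By (3.2) and (3.4),
$$\|\text{commutators}\|_{\mathcal H^\rho}\lesssim m\|(u,v)\|_{\mathcal H^r}+E_r\|u_1\|_{L^\infty}.\tag{4.4}$$
Duhamel's formula then gives
$$\|(u,v)(t)\|_{\mathcal H^r}\lesssim\|(u,v)(\tau)\|_{\mathcal H^r}+\Big|\int_\tau^t\big(\|(F,G)\|_{\mathcal H^r}+m\|(u,v)\|_{\mathcal H^r}+E_r\|u_1\|_{L^\infty}\big)\Big|.\tag{4.5}$$

**Proposition 8.** *Let $0<\sigma\le\epsilon$, let $I'\subset I$ be an interval, and let $\tau\in I'$. Take all time norms over $I'$, and put $\mathcal N_r=\|(u,v)(\tau)\|_{\mathcal H^r}+\|(F,G)\|_{L^1\mathcal H^r}$. Then*

*(a) $\|(u,v)\|_{L^\infty\mathcal H^{1+\sigma}}+|I'|^{-\sigma/4}\|u\|_{L^2C^{\sigma/4}}\lesssim\mathcal N_{1+\sigma}$;*

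*(b) $\|(u,v)\|_{L^\infty\mathcal H^{2+\sigma}}+|I'|^{-\sigma/4}\|u_1\|_{L^2C^{\sigma/4}}\lesssim\mathcal N_{2+\sigma}$;*

*(c) $\|v\|_{L^2C^{-1}}\lesssim\mathcal N_{1+\sigma}$.*

*Proof.* (a) By (4.3) and Duhamel's formula, it suffices to bound the second term when $F=G=0$ and $\mathcal N_{1+\sigma}=1$. Split the data into dyadic frequency pieces, and let $u^\lambda$, $\lambda\ge1$, be the corresponding solutions. By (4.2), Theorem 2 applies to each $u^\lambda$; we use it with exponent $\sigma/4$. Together with (4.3) and $H^2\subset C^{1/2}$, it gives
$$\|u^\lambda\|_{L^2L^\infty}\lesssim|I'|^{\sigma/4}\lambda^{-3\sigma/4},\qquad\|u^\lambda\|_{L^2C^{1/2}}\lesssim|I'|^{1/2}\lambda^{1-\sigma}.$$
Hence $\|u^\lambda\|_{L^2C^{\sigma/4}}\lesssim|I'|^{\sigma/4}\lambda^{-\sigma/4}$, which is summable.

(b) Apply (a) to the pairs $(u,v)$, $\partial(u,v)$ and $(v,\Delta_0u)$. The last pair solves (4.1) with sources
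$$G\qquad\text{and}\qquad\Delta_0F+[\Delta_0,n]v+[D,\Delta_0]u.$$
Since $Dg=\pi$, these commutators are sums of terms $\partial^i\pi\,\partial^ju_1$ with $i+j\le1$, possibly multiplied by $g^{ab}$. So they too obey (4.4) with $r=2+\sigma$. Since $\int_{I'}m\le|I'|^{1/2}$, the left side $\mathcal X$ of (b) satisfies
$$\mathcal X\lesssim\mathcal N_{2+\sigma}+|I'|^{1/2}\mathcal X.$$
This proves (b) on short intervals. The general case follows by subdivision.

(c) Again we may assume that $I'$ is short. Put $\partial_0=1$. Using $(1+\sum_{a=1}^3\partial_a^*\partial_a)^{-1}$, write the identity operator as $\sum_{a=0}^3\partial_a\Lambda_a$, with each $\Lambda_a$ of order $-1$. Let $(u^a,v^a)$ solve (4.1) with $\Lambda_a$ applied to the data and the sources. By (b), $\|\partial_av^a\|_{L^2C^{-1}}\lesssim\mathcal N_{1+\sigma}$.

The remainder $(u,v)-\sum_a\partial_a(u^a,v^a)$ solves (4.1) with zero data. By (4.4) and (b), its sources have $L^1\mathcal H^{1+\sigma}$ norm at most $C|I'|^{1/2}\mathcal N_{1+\sigma}\le\frac12\mathcal N_{1+\sigma}$. Repeat the construction on the remainder and sum the geometric series. ∎

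**Corollary 9.** *Let $(u,v)\in C(I,\mathcal H^2)$ solve (4.1), and suppose that*
$$\|(F,G)\|_{\mathcal H^{1+\sigma}}\lesssim\mathcal D:=m\|(u,v)\|_{\mathcal H^{1+\sigma}}+\|u\|_{L^\infty}+\|v\|_{C^{-1}}.$$
*Then $\|(u,v)\|_{L^\infty\mathcal H^{1+\sigma}}\lesssim\|(u,v)(t_0)\|_{\mathcal H^{1+\sigma}}$.*

*Proof.* By (a) and (c), $\int_{I'}\mathcal D\lesssim|I'|^{1/2}\mathcal N_{1+\sigma}$. Absorb the sources on short intervals and iterate. ∎

## 5. Proof of Theorem 1

### 5.1 Uniform bounds

Take smooth data converging to $(g^0,k^0)$ in $\mathcal H^s$, all within $c_1/4$ of it. They need not satisfy (1.3). By classical existence, each gives a smooth local solution of the reduced system.

Suppose such a solution is controlled on $I$. By (3.1) and (3.4), the pair $(u,v)=(g,-2k)$ solves (4.1) with
$$\|(F,G)\|_{\mathcal H^r}\lesssim mE_r\qquad(r>2).\tag{5.1}$$
Also $\|u_1\|_{L^\infty}\lesssim m$. So (4.5) and Gronwall's inequality give $E_r(t)\lesssim E_r(t_0)$ for every $r>2$. In particular $E_s\lesssim1$.

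Proposition 8(b) with $\sigma=\epsilon$ now gives $\|m\|_{L^2(I)}\lesssim|I|^\alpha$. By (3.1), $\|\partial_t(g,k)\|_{\mathcal H^1}\lesssim1$. Since $2+\epsilon<s$, interpolation gives
$$\|(g,k)(t)-(g,k)(t_0)\|_{\mathcal H^{2+\epsilon}}\lesssim|I|^\vartheta\qquad\text{for some }\vartheta>0.$$

Thus the conditions defining a controlled solution improve strictly when $|I|\le2T_*$, for a small $T_*=T_*(s,t_0,M_0)$. While they hold, every $E_r$ stays bounded, so the solution extends smoothly to the endpoints and can be continued. We obtain controlled solutions $(g_j,k_j,n_j,Y_j)$ on all of $I_*$, with $E_s\lesssim1$.

### 5.2 Convergence and uniqueness

Fix $\sigma=\epsilon/8<\alpha$. We use
$$\|f_1f_2\|_{H^\sigma}\lesssim\|f_1\|_{C^\alpha}\|f_2\|_{H^\sigma},\qquad\|f_1f_2\|_{H^\sigma}\lesssim\|f_1\|_{L^\infty\cap H^1}\|f_2\|_{H^{2\sigma}}.\tag{5.2}$$
The first bound is standard. The second follows by interpolation, since multiplication by $f_1$ maps $L^2\to L^2$ and $H^2\to H^1$.

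Let $(g,k,n,Y)$ be controlled. Let $(g',k',n',Y')$ be any solution of (1.1)–(1.2) on the same interval, with $(g',k')\in C\mathcal H^{2+\epsilon}$ and $(n',Y')\in L^\infty H^2$. Write $\delta f=f'-f$. We claim that
$$\|(\delta g,\delta k)\|_{L^\infty\mathcal H^{1+\sigma}}\lesssim\|(\delta g,\delta k)(t_0)\|_{\mathcal H^{1+\sigma}}.\tag{5.3}$$
Here constants may also depend on these norms of the primed solution and on a lower bound for $g'$.

As in Lemma 7, (3.3) and (3.5) bound $(n',Y')$ in $H^{5/2+\epsilon}$. So $\mathsf w'$ is a bounded multiplier on $H^\sigma$ and on $H^{1+\sigma}$. Define $\mathcal D$ as in Corollary 9 for $(u,v)=(\delta g,-2\delta k)$. For $\mathsf q=f(x,g)\mathsf p_1\mathsf p_2$ we have
$$\delta\mathsf q=\delta f\,\mathsf p_1'\mathsf p_2'+f\,(\mathsf p_1\delta\mathsf p_2+\mathsf p_2\delta\mathsf p_1)+f\,\delta\mathsf p_1\delta\mathsf p_2.$$
Estimate the first two terms by (5.2), and the last by (3.2) with $\beta_1=\beta_2=1$. This gives $\|\delta\mathsf q\|_{H^\sigma}\lesssim\mathcal D$.

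Subtracting the elliptic equations gives
$$B\,\delta n=\delta g^{ab}\partial_a\partial_bn'+\delta\mathsf q\,\mathsf w',\qquad P_g\delta Y=-\delta g^{ab}\partial_a\partial_bY'+\delta\mathsf q\,\mathsf w'+\mathsf q\cdot(\delta n,\partial\delta n).$$
Since $\mathsf q$ is bounded in $H^{1/2+\epsilon}$, multiplication by $\mathsf q$ maps $H^{1+\sigma}\to H^\sigma$. Lemma 7 and (5.2), applied first to $\delta n$ and then to $\delta Y$, give $\|(\delta n,\delta Y)\|_{H^{2+\sigma}}\lesssim\mathcal D$.

By (3.1), $(u,v)$ solves (4.1) with
$$\begin{aligned}F&=-2\delta n\,k'+\delta Y^a\partial_ag'+\delta g\,\mathsf w'+g\,\delta\mathsf w,\\ G&=\delta(ng^{ab})\partial_a\partial_bg'-2\delta Y^a\partial_ak'+2\partial^2\delta n+\delta\mathsf q\,\mathsf w'+\mathsf q\,\delta\mathsf w.\end{aligned}$$
The bounds above and (5.2) give $\|(F,G)\|_{\mathcal H^{1+\sigma}}\lesssim\mathcal D$. Corollary 9 proves (5.3).

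So $(g_j,k_j)$ is Cauchy in $C(I_*,\mathcal H^{1+\sigma})$, and by interpolation in $C(I_*,\mathcal H^{r})$ for all $r<s$. By Lemma 7 and interpolation, $(n_j,Y_j)$ converges in $C(I_*,H^s)$. The limit solves (1.1)–(1.2), and it satisfies (ii) by lower semicontinuity. By (5.3), any solution in the class (i) with the same data is the limit of the same sequence. This proves uniqueness.

### 5.3 The gauge conditions and constraints

For a controlled solution put $u=(A,V)$ and $v=(\mathcal C,\mathcal M)$. By (3.7), twice the Einstein tensor has normal, mixed and tangential components
$$\mathcal G_0=\mathcal C+\operatorname{div}V,\qquad\mathcal G_1=\nabla A+\mathcal M,\qquad\mathcal G_2=\mathcal L_Vg+(\mathcal C-\operatorname{div}V)g.$$
The contracted Bianchi identity reads $\bar\partial\mathcal G_i=n\operatorname{div}\mathcal G_{i+1}+\pi\mathcal G$ for $i=0,1$. Insert the identities
$$\bar\partial\operatorname{div}V=\operatorname{div}(n\mathcal M)-V(n\operatorname{tr}k),\qquad\bar\partial\,dA=d(n\mathcal C),\qquad\operatorname{div}\mathcal L_Vg=\Delta V+\nabla\operatorname{div}V+\mathrm{Ric}(V).$$
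The first two follow from (3.6). The terms $n\operatorname{div}\mathcal M$ and $n\nabla\mathcal C$ cancel. Together with (3.6), this shows that $(u,v)$ solves (4.1) with
$$F=\mathsf wu,\qquad G=\pi\cdot(\partial u,v)+(\partial\pi+\pi\pi)u.$$

Since $\partial\pi+\pi\pi$ is bounded in $H^\epsilon$, (5.2) shows that Corollary 9 applies. The pair $(u,v)\in\mathcal H^{1+\sigma}$ depends continuously on $(g,k)\in\mathcal H^{2+\epsilon}$, and it vanishes for $(g^0,k^0)$ at $t_0$. So it tends to zero along our sequence, uniformly on $I_*$. The limit therefore satisfies (1.3).

### 5.4 Continuity in time

**Lemma 10.** *Let $2<r\le s$. Let $(u_j,v_j)$ be smooth solutions of (4.1) for the $j$-th metric. Suppose they are bounded in $L^\infty\mathcal H^r$, have sources bounded in $L^2\mathcal H^r$, and converge in $C\mathcal H^1$. Then the limit lies in $C\mathcal H^r$.*

*Proof.* Write $r=l+\rho$ as in (4.4). Let $W_j$ be a derivative of $(u_j,v_j)$ of order at most $l$. By interpolation it converges in $C\mathcal H^1$ to some $W$. By (4.4) and Proposition 8(b), $W_j$ solves (4.1) with sources bounded in $L^2\mathcal H^\rho$. Duhamel's formula, (4.3) and lower semicontinuity give
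$$\|W(t)-W(\tau)\|_{\mathcal H^\rho}\le\sup_j\|(\mathcal U_j(t,\tau)-1)W(\tau)\|_{\mathcal H^\rho}+C|t-\tau|^{1/2}.$$
For smooth $W_0$, the function $(\mathcal U_j(t,\tau)-1)W_0$ is bounded in $\mathcal H^{2+\epsilon}$ and is $O(|t-\tau|)$ in $\mathcal H^1$, uniformly in $j$. So it tends to zero in $\mathcal H^\rho$ as $t\to\tau$, uniformly in $j$. By (4.3) and density, the same holds for $W_0=W(\tau)$. ∎

By (5.1), Lemma 10 gives $(g,k)\in C(I_*,\mathcal H^s)$. Then (3.1) gives $(g,k)\in C^1(I_*,\mathcal H^{s-1})$. This completes (i) and (ii).

### 5.5 The linear wave equation

By (4.2), the equation $\Box_{\mathbf g}\psi=0$ is (4.1) for $(u,v)=(\psi,\mathbf T\psi)$, with $F=0$ and $G=\pi\cdot(\partial u,v)$. For each smooth metric $\mathbf g_j$, (3.2) and (3.4) give
$$\|G\|_{H^{r-1}}\lesssim m\|(u,v)\|_{\mathcal H^r}+\|u_1\|_{L^\infty}\qquad(2<r\le s).$$
Use Proposition 8(b) with $\sigma=\min(r-2,\epsilon)$, absorbing $G$ on short intervals. Then use (4.5) and Gronwall's inequality. Uniformly in $j$, we get on $I_*$
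$$\|(u,v)\|_{L^\infty\mathcal H^r}+\|u_1\|_{L^2L^\infty}\lesssim\|(u,v)(\tau)\|_{\mathcal H^r}.\tag{5.4}$$

Solve the equation for $\mathbf g_j$ with smooth data converging to the given data. By Arzelà–Ascoli, a subsequence converges in $C\mathcal H^2$ to a solution for $\mathbf g$. The limit satisfies (5.4), and it lies in $C\mathcal H^r$ by Lemma 10.

The $\mathcal H^1$ energy computation of §4 remains valid for the limit metric and solutions in $C\mathcal H^2$. This gives uniqueness. Finally, $\partial_t\psi=nv+Y\psi$, and $n^{\pm1},Y\in C(I_*,H^s)$ are multipliers on $H^{r-1}$. This proves (iii).

For (iv), note that the a priori estimates in §5.1 and (5.4) use the invertibility of $P_g$ only to bound $\|Y\|_{H^2}$ in Lemma 7. If $|Y|_g\le n$, then $\|Y\|_{L^2}\lesssim\|n\|_{L^2}\lesssim1$, and (1.2) with (3.3) gives the same bound. Theorem 1 is proved. ∎

## References

[AM] L. Andersson, V. Moncrief, *Elliptic–hyperbolic systems and the Einstein equations*, Ann. Henri Poincaré 4 (2003); arXiv:gr-qc/0110111.

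[BC] H. Bahouri, J.-Y. Chemin, *Équations d'ondes quasilinéaires et estimations de Strichartz*, Amer. J. Math. 121 (1999).

[KM] S. Klainerman, M. Machedon, *Space-time estimates for null forms and the local existence theorem*, Comm. Pure Appl. Math. 46 (1993).

[KR1] S. Klainerman, I. Rodnianski, *Improved local well-posedness for quasilinear wave equations in dimension three*, Duke Math. J. 117 (2003).

[KR2] S. Klainerman, I. Rodnianski, *Rough solutions of the Einstein-vacuum equations* and *The causal structure of microlocalized rough Einstein metrics*, Ann. of Math. 161 (2005); *Ricci defects of microlocalized Einstein metrics*, J. Hyperbolic Differ. Equ. 1 (2004).

[KR3] S. Klainerman, I. Rodnianski, *A Kirchoff–Sobolev parametrix for the wave equation and applications*, J. Hyperbolic Differ. Equ. 4 (2007).

[KRS] S. Klainerman, I. Rodnianski, J. Szeftel, *The bounded $L^2$ curvature conjecture*, Invent. Math. 202 (2015).

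[KW] L. Kolasa, T. Wolff, *On some variants of the Kakeya problem*, Pacific J. Math. 190 (1999), 111–154.

[ST] H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005), 291–366.

[T] D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002).

[W1] Q. Wang, *Rough solutions of Einstein vacuum equations in CMCSH gauge*, Comm. Math. Phys. 328 (2014); arXiv:1201.0049.

[W2] Q. Wang, *Improved breakdown criterion for Einstein vacuum equations in CMC gauge*, Comm. Pure Appl. Math. 65 (2012); *Causal geometry of rough Einstein CMCSH spacetime*, J. Hyperbolic Differ. Equ. 11 (2014).

[W3] Q. Wang, *A geometric approach for sharp local well-posedness of quasilinear wave equations*, Ann. PDE 3 (2017); arXiv:1408.3780.
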